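\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Sc}{\mathcal S}
\newcommand{\U}{\mathcal U}
\newcommand{\Y}{\mathcal Y}
\newcommand{\tG}{\widetilde G}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\m}{\mathfrak m}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\chr}{char}

\title{Multiplicity One Theorems over Arbitrary Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

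\begin{document}
\begin{abstract}
For unitary, orthogonal and special orthogonal groups $G_n\subset G_{n+1}$ over a
non-archimedean local field, multiplicity one for restriction is known when the
characteristic is not $2$ (\cite{AGRS}, \cite{Wald}, \cite{M2}). We prove it over every
non-archimedean local field, together with multiplicity one for Jacobi groups and the
uniqueness of Bessel models.

We also determine the coefficient fields for which the theorem is true, for these groups and
for $GL$. Over an algebraically closed field of characteristic $\ell$ different from the
residue characteristic, multiplicity one holds if and only if $\ell$ divides none of
$q-1,\dots,q^r-1$. Here $r$ is the split rank of $G_n$, and $q$ is the size of the residue
field of the field of scalars. The same condition is necessary and sufficient for the
underlying theorem on invariant distributions.
\end{abstract}
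\maketitle

\section{Introduction}
Let $F$ be a non-archimedean local field of any characteristic, with residue characteristic
$p$. Let $K$ be a separable quadratic extension of $F$ in the unitary case, and $K=F$
otherwise. Let $q$ be the size of the residue field of $K$. Representations and distributions
have coefficients in an algebraically closed field $C$ of characteristic $\ell\ne p$.

Call a quadratic form $Q$ \emph{regular} if its polar form $\ip xy=Q(x+y)-Q(x)-Q(y)$ is
non-degenerate. The Dickson invariant of an isometry $g$ of a regular form is the parity
$D(g)\in\{0,1\}$ of the rank of $g-1$, and $SO$ is its kernel. We consider the following pairs
$H\subset G$, attached to a space $W$ and a hyperplane $V\neq0$.
\begin{itemize}
\item Type $GL$: $G=GL_{n+1}(F)$ and $H=GL_n(F)$.
\item Types $U,O,SO$: $W$ is a non-degenerate Hermitian or regular quadratic space, and
$V=e^\perp$ for an anisotropic vector $e$. The group $G$ is $U(W)$, $O(W)$ or $SO(W)$, and $H$
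is the stabilizer of $e$.
\item Types $O,SO$, second family: $\chr F=2$, $V$ is regular, and $W=V\perp Fe$ with
$Q(e)\ne0$. Here $G=O(W)=SO(W)$, and $H$ is $O(V)$ or $SO(V)$.
\end{itemize}
In characteristic $2$ regular spaces have even dimension, so the second family supplies the
pairs with $\dim W$ odd. In the first family $H$ is $U(V)$, $O(V)$ or $SO(V)$, except that it
is $SO(V)\times\mathbb Z/2$ for type $O$ in characteristic $2$.

\begin{theorem}\label{complex}
Let $(G,H)$ be any of these pairs, over any $F$. For all irreducible smooth complex
representations $\pi$ of $G$ and $\rho$ of $H$,
$$\dim\Hom_H(\pi,\rho)\le1.$$
\end{theorem}

This is a special case of a theorem for all coefficient fields. Let $r$ be the Witt index of
$V$, with $r=n$ in type $GL$. Define an anti-involution $\sigma$ of $G$ preserving $H$ as
follows. In type $GL$ it is transposition, and otherwise $\sigma(g)=Tg^{-1}T$. In type $O$ take
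$T=1$. In type $U$ let $T$ be conjugation of coordinates in an orthogonal basis containing $e$.
In type $SO$ let $T$ be $1$ if $\lfloor\dim W/2\rfloor$ is even, and the reflection in an
anisotropic vector of $V$ otherwise.

\begin{theorem}\label{main}
The following are equivalent.
\begin{enumerate}
\item[(a)] $\dim\Hom_H(\pi,\rho)\le1$ for all irreducible smooth $C$-representations $\pi$ of
$G$ and $\rho$ of $H$.
\item[(b)] Every $C$-valued distribution on $G$ that is invariant under conjugation by $H$ is
invariant under $\sigma$.
\item[(c)] $q^k\neq1$ in $C$ for $1\le k\le r$.
\end{enumerate}
\end{theorem}
We refer to condition (c) as $(B_r)$.

Next let $V$ be symplectic, Hermitian or regular quadratic, of Witt index $r$, and let $S$ be
$Sp(V)$, $U(V)$, $O(V)$ or $SO(V)$. The Heisenberg group $\mathcal H$ is $V\times F$ in the
symplectic case and $\{(v,t)\in V\times K: t+\bar t=\ip vv\}$ in the Hermitian case, with
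$$(v,t)(v',t')=(v+v',\,t+t'+\ip v{v'}).$$
In the orthogonal case $\mathcal H=V$. Put $J=\mathcal H\rtimes S$. Choose a conjugate-linear
involution $T$ of $V$ with $\ip{Tx}{Ty}=\ip yx$. For $O$ and $SO$ require $T\in O(V)$, and for
$SO$ also $D(T)\equiv\lfloor\dim V/2\rfloor$. The maps $g\mapsto Tg^{-1}T$ and
$(v,t)\mapsto(Tv,t)$ define an anti-involution $\sigma$ of $J$.

\begin{theorem}\label{jacobi}
Assume $\ell\ne2$ and $(B_r)$. Every distribution on $J$ that is invariant under conjugation by
$S$ is invariant under $\sigma$. Consequently $\dim\Hom_S(\pi,\rho)\le1$ for all irreducible
admissible representations $\pi$ of $J$ and $\rho$ of $S$.
\end{theorem}

\subsection{Corollaries of the main theorems}
Let $V_0\subset V_1$ define a pair of type $U$ or $SO$, with smaller group $H_0$. Write
$V_0=\ker\phi$ for a linear form $\phi$ on $V_1$. Let $V=V_1\perp(Y\oplus Y^*)$, where $Y,Y^*$
are totally singular with dual bases $y_i,y_i^*$ ($1\le i\le k$). Let $G_V$ be $U(V)$ or
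$SO(V)$, and let $N$ be the unipotent radical of the stabilizer of the flag defined by the
$y_i$. For $n\in N$ let $x_n$ be the $V_1$-component of $ny_k^*$. For a non-trivial character
$\psi$ of $K$ put $\nu(n)=\psi\big(\phi(x_n)+\sum_{i<k}\ip{ny_{i+1}}{y_i^*}\big)$.

\begin{corollary}[Uniqueness of Bessel models]\label{bessel}
Over any $F$, all irreducible smooth complex representations $\pi$ of $G_V$ and $\pi_0$ of $H_0$
satisfy $\dim\Hom_{H_0N}(\pi,\pi_0\otimes\nu)\le1$.
\end{corollary}

The second corollary is particular to characteristic $2$. For $W$ in the second family, the
action on $W/Fe$ embeds $SO(W)$ as a closed subgroup of $Sp(W/Fe)$.

\begin{corollary}\label{exotic}
Let $\chr F=2$ and $\dim W=2m+1$, and assume $(B_m)$. All irreducible smooth representations
$\pi$ of $Sp_{2m}(F)$ and $\rho$ of $SO(W)$ satisfy $\dim\Hom_{SO(W)}(\pi,\rho)\le1$.
\end{corollary}

\begin{remark}
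We do not treat $\ell=p$, or Fourier--Jacobi models of higher corank in characteristic $2$. The
necessity of $(B_r)$ is claimed only in Theorem \ref{main}.
\end{remark}

\subsection{Comparison with previous works}
For complex coefficients and $\chr F=0$, the theorems are due to Aizenbud, Gourevitch, Rallis
and Schiffmann \cite{AGRS}, to Waldspurger \cite{Wald} for $SO$, and to Sun \cite{Sun} for
Jacobi groups. Mezer \cite{M2} extended them to odd characteristic. For $GL$, multiplicity one
in every characteristic is in \cite{AAG}, and the theorem on distributions is in \cite{M1} and
\cite{M3}. For $\ell>0$, S\'echerre and Venketasubramanian \cite{SV} found multiplicity two in
type $GL$ when $q\equiv1\pmod\ell$. To our knowledge, the other types in characteristic $2$ and
the criterion of Theorem \ref{main} are new. Our proofs do not assume the earlier multiplicity
one theorems.

In Section \ref{reform} we pass to $G(V)\times V$, as in \cite{RS} and \cite{AGRS}. An open
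subset $X_r$ is introduced so that only the rank of the smaller group matters. The second family
needs a separate reduction.

Section \ref{GL} treats $GL$ by the method of \cite{RS}, \cite{AG} and \cite{M1}, keeping track
of the powers of $q$ that occur.

Section \ref{descent} is a descent along the characteristic polynomial, as in \cite{M2}. With a
refinement of \cite[Chapter 4]{MVW}, it settles the unitary and symplectic cases. That these
cases should follow from $GL$ is suggested by \cite{RS}, where the unitary and orthogonal cases
are reduced to $GL$ in characteristic $0$.

Sections \ref{auto}--\ref{null} treat unipotent elements of orthogonal groups. In characteristic
$2$ there is no Cayley transform for these groups, and there are infinitely many rational
unipotent classes, so we work on the group and use no classification of classes. The maps
$\rho_f$ come from \cite{M1}, and the maps $\eta_t$ are group versions of automorphisms in
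\cite{AGRS}. The main new step is in Section \ref{null}. A second Fourier transform, along a
unipotent radical, gives a degree of homogeneity that conflicts with the usual one.

Section \ref{failure} constructs counterexamples when $(B_r)$ fails. Section \ref{cors} proves
the corollaries, following \cite[Section 15]{GGP} for Bessel models.

\section{Preliminaries and notation}
\subsection{Distributions}
We use the language of \cite{BZ}. Let $\Sc(X)$ be the space of locally constant, compactly
supported $C$-valued functions on an $l$-space $X$, and $\Sc^*(X)$ its dual. A subspace of
$\Sc^*(X)$ is \emph{closed} if it is the annihilator of a subspace of $\Sc(X)$. Fix a
homomorphism $\mathbb Z[\mu_{p^\infty},p^{\pm1/2}]\to C$. Through it, a non-trivial additive
character $\psi$, Haar measures, absolute values and Weil indices take values in $C$. The next
two statements are from \cite[1.4, 1.5]{Ber}. Their proofs need only a $C$-valued Haar measure.

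\begin{theorem}[Localization principle]
Let $X\to B$ be a continuous map of $l$-spaces. A closed $\Sc(B)$-submodule of $\Sc^*(X)$ is the
closed span of those of its elements that are supported in one fiber.
\end{theorem}

\begin{theorem}[Frobenius descent]
Let $\Gamma_0\subset\Gamma$ be unimodular $l$-groups, let $X\to\Gamma/\Gamma_0$ be an
equivariant map with fiber $X_0$, and let $\chi$ be a character with $\chi^2=1$. The formula
$$\xi(\varphi)=\int_{\Gamma/\Gamma_0}\chi(h)\,\zeta\big(x\mapsto\varphi(hx)\big)\,dh$$
is a bijection $\zeta\mapsto\xi$ from $\Sc^*(X_0)^{\Gamma_0,\chi}$ to $\Sc^*(X)^{\Gamma,\chi}$,
and $\operatorname{supp}\zeta=X_0\cap\operatorname{supp}\xi$.
\end{theorem}
By this formula, descent commutes with equivariant operations along the fibers, such as partial
Fourier transforms.

\begin{lemma}\label{orbit}
Let $\Gamma$ act on $X$ constructively; algebraic actions do so \cite[6.15]{BZ}. Let $\chi$ be a
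character, and suppose each point is fixed by an element $s$ of finite order with
$\chi(s)\ne1$. Then $\Sc^*(X)^{\Gamma,\chi}=0$.
\end{lemma}
\begin{proof}
The support of a non-zero equivariant distribution has a non-empty invariant open subset with
Hausdorff quotient \cite[6.8]{BZ}. Localization gives a non-zero equivariant distribution on one
orbit. On the stabilizer, $\chi$ is then a ratio of modulus characters, so it is trivial on
elements of finite order.
\end{proof}

From now on all groups have an open pro-$p$ subgroup.

\begin{lemma}\label{twist}
Let a unimodular group $\Gamma$ act on $\Omega$, and on itself by conjugation. Let $\chi^2=1$ and
$\xi\in\Sc^*(\Gamma\times\Omega)^{\Gamma,\chi}$. The map $(g,z)\mapsto(g,gz)$ sends $\xi$ to
$\chi(g)\xi$.
\end{lemma}
\begin{proof}
Take $\varphi\in\Sc(\Omega)$ and a small open pro-$p$ subgroup $L$ fixing it. The pull-back of
$1_{Lg_0}\otimes\varphi$ by this map equals the pull-back of $1_{g_0L}\otimes\varphi$ by the
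action of $g_0$. By unimodularity, $1_{g_0L}\otimes\varphi$ and $1_{Lg_0}\otimes\varphi$ have the
same average under $L$.
\end{proof}

\begin{lemma}[Gelfand--Kazhdan criterion]\label{GKlemma}
Let $H\subset G$ be unimodular, and let $\sigma$ be an anti-involution of $G$ that preserves $H$
and fixes every $H$-conjugation invariant distribution. Then $\dim\Hom_H(\pi,\rho)\le1$ for
irreducible admissible $\pi$ and $\rho$.
\end{lemma}
\begin{proof}
The argument of \cite{GK} works over $C$. Put $\Pi=\pi\boxtimes\rho^\vee$. The characters of
$\pi$ and $\rho$ are $H$-invariant distributions on $G$, so $\sigma$ fixes them. By linear
independence of characters \cite[I.6]{Vig}, $\Pi^\vee$ is the twist of $\Pi$ by
$g\mapsto\sigma(g)^{-1}$. So if $\Pi$ has an $H$-invariant linear form $\lambda\neq0$, then
$\Pi^\vee$ has one, say $\mu\ne0$.

The distribution $B(f)=\lambda(\Pi(f)\mu)$ on $G\times H$ is bi-invariant under the diagonal $H$.
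It comes from an $H$-invariant distribution on $G$ through $(g,h)\mapsto gh^{-1}$, so it is
$\sigma$-invariant. Hence $\sigma$ exchanges the two kernels of $B(f_1*f_2)$, which are
$\{f:\lambda\circ\Pi(f)=0\}$ and $\{f:\Pi(f)\mu=0\}$. The first is therefore independent of
$\lambda$. By Schur's lemma $\lambda$ is unique up to a scalar.
\end{proof}
Irreducible smooth representations of the groups in Theorem \ref{main} are admissible
\cite[II.2]{Vig}, so (b) implies (a).

The next lemma is from \cite{RS}; see \cite{M3} for split forms in characteristic $2$. The
\emph{cone} of a quadratic space is the set $Q=0$. A distribution is supported on it if and only
if it is fixed by multiplication by $\psi(tQ)$ for all $t\in F$.

\begin{lemma}\label{homog}
Let $\eta$ be a distribution on a regular quadratic space of dimension $n$. If $\eta$ and its
Fourier transform $\hat\eta$ are supported on the cone, then
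$$\eta(\varphi(a\,\cdot))=\kappa(a)|a|^{-n/2}\eta(\varphi)\qquad(a\in F^\times).$$
Here $\kappa(a)\in C^\times$ depends only on the Witt class of $Q$ and the square class of $a$,
and $\kappa(1)=1$.
\end{lemma}
\begin{proof}
In every characteristic, the Fourier transform of $\psi(tQ)$ is
$\gamma(tQ)|t|^{-n/2}\psi(-Q/t)$, where the Weil index $\gamma$ is a character of the Witt group
\cite{Weil}. This is an identity of finite sums, so it specializes to $C$. Hence $\eta$ is fixed
by convolution with $\gamma(tQ)^{-1}|t|^{n/2}\psi(tQ)$. Since
$$\psi(-tQ)\cdot\big(\psi(tQ)*(\psi(-tQ)\varphi)\big)=\hat\varphi(-t\,\cdot),$$
we get $\eta(\hat\varphi(-t\,\cdot))=\gamma(tQ)|t|^{-n/2}\eta(\varphi)$. Compare $t=a$ with
$t=1$, and put $\kappa(a)=\gamma(aQ)/\gamma(Q)$.
\end{proof}

Suppose the additive group of a regular quadratic space $E$ acts on $X$. By Fourier transform,
$\Sc(X)$ becomes a non-degenerate module over $\Sc(E)$ with its pointwise product. So all locally
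constant functions on $E$ act on $\Sc^*(X)$. The support of a distribution for this action is its
\emph{spectrum}. It lies in the cone exactly when all $\psi(tQ)$ act trivially on the
distribution.

\subsection{Classical groups}
Let $V$ be a Hermitian, symplectic or regular quadratic space of dimension $n$, and $G(V)$ its
full isometry group. A subspace is \emph{totally singular} if the form ($Q$ in the orthogonal
case) vanishes on it, and \emph{isotropic} if $\ip\cdot\cdot$ does. For $g\in G(V)$ and $v\in V$
put $Z(g,v)=K[g]v$.

Let $\tG(V)$ consist of the pairs $(T,1)$ with $T\in G(V)$, and the pairs $(T,-1)$ with $T$
conjugate-linear and $\ip{Tx}{Ty}=\ip yx$. In the orthogonal case we require $T\in O(V)$ in both,
and write $\iota=(1,-1)$. This group acts on $G(V)\times V$ by
$$(T,\epsilon)(g,v)=(Tg^\epsilon T^{-1},Tv).$$
In the orthogonal case put $\delta(g)=\lfloor(n-D(g))/2\rfloor$ and fix a sign $u=\pm1$. In the
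other cases put $D=\delta=0$ and $u=1$.

\begin{definition}
A distribution on a $\tG(V)$-stable locally closed subset of $G(V)\times V$ is \emph{equivariant}
if each $(T,1)$ multiplies it by $u^{D(T)}$. It is \emph{skew} if, in addition, each $(T,-1)$
multiplies it by the locally constant function $-u^{D(T)+\delta(g)}$.
\end{definition}

In the orthogonal case $r_v$ denotes the reflection in $v$. For singular $z$ and $x\in z^\perp$,
the Eichler transformation is
$$E_{z,x}(y)=y+\ip yzx-\ip yxz-Q(x)\ip yzz.$$
It is additive in $x\in z^\perp/Fz$, and $E_{az,x}=E_{z,ax}$. The spinor norm
$\theta:O(V)\to F^\times/F^{\times2}$ is the continuous homomorphism with $\theta(r_v)=Q(v)$. Both
$D$ and $\theta$ are trivial on Eichler transformations. Note that
\begin{equation}\label{QN}
Q((g-1)x)=-\ip{(g-1)x}x\qquad(g\in O(V)).
\end{equation}
The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{reverse}
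Let the characteristic polynomial of $g\in G(V)$ be a power of an irreducible polynomial $f$.
\begin{enumerate}
\item[(i)] $V$ is an orthogonal sum of $g$-stable subspaces, each free over a ring $K[x]/f^d$.
\item[(ii)] In the orthogonal case assume $f\ne x\pm1$. Then for every $v$, the point $(g,v)$ is
fixed by some $(T,-1)\in\tG(V)$ with $T^2=1$ and $D(T)\equiv\delta(g)\pmod 2$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{kernel}
Let $g\in O(V)$ be unipotent, and let $I$ be a maximal $g$-stable totally singular subspace.
\begin{enumerate}
\item[(i)] Up to isomorphism, $I^\perp/I$ with its induced isometry does not depend on $I$. Put
$i(g)=\dim I$, and call $g$ \emph{split} if this isometry is trivial. If $g$ is split, $i(g)$ is
the Witt index of $V$.
\item[(ii)] If $\chr F\ne2$, then $g$ is split. If $\chr F=2$, the pair $(D(g),\theta(g))$
determines both $i(g)$ and whether $g$ is split.
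\end{enumerate}
\end{lemma}

\begin{lemma}\label{tangent}
Let $A_t$ be a polynomial curve of matrices with constant characteristic polynomial. Suppose that
no $A_t$ has a conjugacy class of larger dimension than that of $A_0$. Then $\tr(BA_0')=0$ for
every $B$ commuting with $A_0$.
\end{lemma}
\begin{proof}
There are finitely many classes with this characteristic polynomial. The class of $A_0$ is Zariski
open in the union of those of at most its dimension, so the curve lies in it near $t=0$.
Centralizers in $GL_n$ are smooth, so the tangent space of this class is $[A_0,\gl_n]$.
\end{proof}

\section{Reformulations of the problem}\label{reform}
Let $i(g,v)$ be the largest dimension of a $g$-stable totally singular subspace of $v^\perp$. Put
$$X_r(V)=\{(g,v)\in G(V)\times V: i(g,v)\le r\}.$$
This set is $\tG(V)$-stable, and it is open because Grassmannians are compact. It is all of
$G(V)\times V$ if the Witt index of $V$ is at most $r$.

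\begin{theorem}\label{goal}
Assume $\ell\ne2$ and $(B_r)$. Every skew distribution on $X_r(V)$ is zero. Equivalently, each
$(T,-1)$ multiplies every equivariant distribution on $X_r(V)$ by $u^{D(T)+\delta(g)}$.
\end{theorem}

For a $K$-vector space $Y$ and $(A,v,\phi)\in\gl(Y)\times Y\times Y^*$, let $h(A,v,\phi)$ be the
rank of the Hankel matrix $(\phi A^{i+j}v)_{i,j\ge0}$. A non-degenerate symmetric bilinear form on
$Y$ defines a transposition $(A,v,\phi)\mapsto(A^t,\phi^t,v^t)$. Any two transpositions differ by
an element of $GL(Y)$.

\begin{theorem}\label{goalGL}
Assume $\ell\ne2$ and $(B_r)$. Every $GL(Y)$-invariant distribution on the open set
$\{h\ge\dim Y-r\}$ is invariant under transposition.
\end{theorem}

\begin{proof}[Proof that Theorems \ref{goal} and \ref{goalGL} give (c)$\Rightarrow$(b)]
Assume first that $\ell\neq2$. In type $GL$, take $\dim Y=n+1$. Localize along $\det A$, and apply
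Frobenius descent over $\{\phi(v)=1\}$, where $h\geq1$.

For type $U$ and the first orthogonal family, let $\Omega\subset W$ be the set of vectors of the
same length as $e$. It is one orbit by Witt's theorem, and $G(W)\times\Omega$ is closed in
$X_r(W)$. Frobenius descent with $u=1$ gives (b) in types $U$ and $O$. In type $SO$, write an
$H$-invariant distribution as a sum of two that are equivariant for the stabilizer of $e$ in
$O(W)$, with $u=1$ and $u=-1$. Inversion multiplies each by $u^{\lfloor\dim W/2\rfloor}$, and so
does conjugation by $T$.

For the second family put $c=Q(e)$, and consider the $O(V)$-equivariant map
$$\Phi:O(V)\times\{z\in V:Q(z)\ne c\}\to O(W),\qquad\Phi(h,z)=h\,r_{z+e}.$$
For $g\in O(W)$ and $x\in V$, write the $e$-coordinate of $gx$ as $\ip xy$ with $y=y_g\in V$. Then
$g=\Phi(h,z)$ for a (necessarily unique) $h$ if and only if $y=z/(Q(z)+c)$. Equivalently,
$z=cy/t$ with $t\neq0$ and $t^2+t=cQ(y)$. Such a $t$ exists in $F$. Indeed, the forms $Q$ and
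$Q+c\ip\cdot y^2$ on $V$ are isometric, and their Arf invariants differ by $cQ(y)$. The equation
for $t$ is separable, so $\Phi$ is a surjective local homeomorphism, and pull-back of
distributions by $\Phi$ is injective.

Inversion on $O(W)$ lifts to $(h,z)\mapsto(h^{-1},hz)$. Localize along $Q(z)$ and apply Theorem
\ref{goal} and Lemma \ref{twist}. The lift multiplies an equivariant distribution by
$u^{\delta(h)+D(h)}=u^{\dim V/2}$. This gives (b) as before.

If $\ell=2$, then $(B_r)$ forces $r=0$, so $H$ is compact. Apply the complex case to the invariant
measure on an $H$-orbit. It shows that $\sigma$ preserves each orbit. The invariant $C$-valued
distributions on an orbit form a line, on which $\sigma$ acts by $\pm1=1$. Now localize along the
map from $G$ to its space of $H$-orbits.
\end{proof}

\begin{proof}[Proof that Theorem \ref{goal} implies Theorem \ref{jacobi}]
Give $(v,t)g\in J$ the coordinates $(g,v,t)$. In the Hermitian case replace $t$ by
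$t-\omega\ip vv$, where $\omega+\bar\omega=1$. The last coordinate then ranges over a fixed
$F$-line, and neither $S$ nor $\sigma$ changes it. On the other coordinates
$\sigma(g,v)=(Tg^{-1}T,Tg^{-1}v)$. By Lemma \ref{twist}, $\sigma$ acts on $S$-invariant
distributions as $(T,-1)$ does. Apply Theorem \ref{goal}, with both values of $u$ if $S=SO(V)$,
and then Lemma \ref{GKlemma}.
\end{proof}

In Sections \ref{GL}--\ref{null} we assume $\ell\ne2$ and $(B_r)$.

\section{The general linear group}\label{GL}
\begin{lemma}\label{block}
Let $R=K[x]/f^d$ with $f$ irreducible and $\dim_KR\le r$. Let $\m$ be its maximal ideal, and
$\lambda$ a linear form on $R$ that is non-zero on $\m^{d-1}$. Let $\eta\in\Sc^*(R^2)$ be
invariant under $(a,b)\mapsto(ta,t^{-1}b)$ for $t\in K^\times$. Suppose that $\eta$ and its Fourier
transform for the form $\lambda(ab)$ are supported on $\{ab=0\}$. Then $\eta=0$ if $d$ is odd, and
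$\eta$ is a multiple of Haar measure on $\m^{d/2}\times\m^{d/2}$ if $d$ is even.
\end{lemma}
\begin{proof}
Both distributions are fixed by $\psi(\lambda(tab))$ for all $t\in R$. After a Fourier transform in
$b$ alone, this says that $\eta$ is invariant under the elementary matrices, which generate
$SL_2(R)$. The $d+1$ orbits of $SL_2(R)$ on $R^2$ each carry at most a line of invariant
distributions. So the Haar measures on the $\m^iR^2$ span the invariant distributions.

Transforming back, $\eta$ is a combination of the Haar measures on $\m^i\times\m^{d-i}$, and these
are linearly independent. A uniformizer of $K$ multiplies the $i$-th by $q^{\pm(d-2i)\deg f}$. By
$(B_r)$ only $2i=d$ can occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{goalGL}]
We use induction on $n=\dim Y$, the case $n=0$ being trivial. Call an invariant distribution skew
if transposition negates it.

Let $U_j$ be the open set where $\det(\phi A^{a+b}v)_{0\le a,b<j}\ne0$. A point with $h=j\ge1$ lies
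in $U_j$, because $v,\dots,A^{j-1}v$ is a basis of $K[A]v$ modulo the annihilator of $\phi K[A]$,
and similarly for $\phi$. Suppose $j\geq1$ and $n-j\le r$. On $U_j$, localize along the numbers
$\phi A^iv$ for $i<2j$. Then apply Frobenius descent along $(A^av,\phi A^a)_{0\le a<j}$.

These vectors and covectors determine a decomposition $Y=Y_1\oplus Y_2$ with $\dim Y_1=j$. Their
pairing matrix is symmetric, so some transposition fixes them. On the fiber, the block $A_{11}$ is
fixed and symmetric, and $A_{22}$ is arbitrary. The block $A_{21}$ is given by the vector
$A_{21}A^{j-1}v$, and $A_{12}$ similarly by a covector. So the fiber is
$\gl(Y_2)\times Y_2\times Y_2^*$ with its usual transposition. By induction $U_j$ carries no
non-zero skew distribution.

This proves the theorem if $n>r$. If $n\le r$, it shows that all skew distributions are supported
on $\{h=0\}$. Localize along the characteristic polynomial of $A$, and suppose that the space
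$\mathcal B$ of skew distributions on some fiber is non-zero. It is stable under Fourier transform
on $Y\oplus Y^*$. It is also stable under $(A,v,\phi)\mapsto(A+tv\phi,v,\phi)$, since these maps
preserve the characteristic polynomial on $\{h=0\}$.

Among the classes of $A$ that occur in supports of elements of $\mathcal B$, choose one,
$\mathcal O$, of largest dimension. By Lemma \ref{tangent}, a point of such a support with
$A\in\mathcal O$ satisfies $\phi Bv=0$ for all $B$ commuting with $A$. Restrict to $\mathcal O$ and
apply Frobenius descent. The centralizer is unimodular, because the trace form gives $\mathcal O$
an invariant symplectic form. We obtain $\eta\ne0$ on $Y\oplus Y^*$, invariant under the centralizer
of $A$ and negated by any transposition fixing $A$. Both $\eta$ and $\hat\eta$ are supported where
all $\phi Bv$ vanish.

Write $Y=\bigoplus R_i$ as a sum of primary cyclic $K[A]$-modules, and identify $Y^*$ with $Y$ by the
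form $\bigoplus\lambda_i(ab)$. Lemma \ref{block} applies to each factor $R_i^2$. So $\eta$ is a
multiple of the product of the Haar measures found there. The transposition for this form fixes $A$
and exchanges the two copies of $Y$. It therefore fixes $\eta$, a contradiction.
\end{proof}

\section{Harish-Chandra descent}\label{descent}
We prove Theorem \ref{goal} by induction on $n=\dim V$, the case $n=0$ being trivial. In Sections
\ref{descent}--\ref{null} write $G=G(V)$ and $X_r=X_r(V)$.

\begin{proposition}\label{desc}
Theorem \ref{goal} holds in the unitary and symplectic cases. In the orthogonal case, every skew
distribution on $X_r$ is supported where $g$ or $-g$ is unipotent.
\end{proposition}
\begin{proof}
Localize along the characteristic polynomial $P$ of $g$ and along $D(g)$. For monic $f$ with
$f(0)\neq0$, let $f^\dagger$ be the monic multiple of $x^{\deg f}\bar f(x^{-1})$. Then
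$P=P^\dagger$, and there are three cases.

\emph{Case 1: $P=P_1P_2$, with $P_j=P_j^\dagger$ coprime and non-constant.} Send $g$ to the
orthogonal decomposition $V=V_1\perp V_2$, where $V_j=\ker P_j(g)$. The orbits on such decompositions
are open, since the isometry class of a non-degenerate form is locally constant. So we may apply
Frobenius descent on each orbit. A $g$-stable subspace is the sum of its intersections with the
$V_j$, so $i(g,v)=i(g_1,v_1)+i(g_2,v_2)$. The fiber is thus a closed subset of
$\bigcup_aX_a(V_1)\times X_{r-a}(V_2)$.

By induction, $(T_1\oplus T_2,-1)$ multiplies an equivariant distribution there by
$u^{D(T_1)+D(T_2)+\delta(g_1)+\delta(g_2)}$. It remains to see that
$\delta(g)=\delta(g_1)+\delta(g_2)$ in the orthogonal case. If $\chr F\neq2$, then
$2\delta(g)=n-e_+-e_-$, where $e_\pm\in\{0,1\}$ is the parity of the multiplicity of the root $\pm1$
of $P$. If $\chr F=2$, then $\delta(g)=n/2-D(g)$, and $D(g_j)=0$ unless $P_j(1)=0$. Both expressions
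are additive because $P_1$ and $P_2$ are coprime.

\emph{Case 2: $P=(ff^\dagger)^m$, with $f\ne f^\dagger$ irreducible.} The two primary components
$Y,Y'$ of $V$ are in duality and totally singular; in the orthogonal case use \eqref{QN}. Apply
Frobenius descent along $(Y,Y')$. The fiber lies in $\gl(Y)\times Y\times Y^*$. The stabilizer is
generated by $GL(Y)$ and $(T,-1)$, where $T$ exchanges dual bases of $Y$ and $Y'$. This element acts
as transposition. In the orthogonal case $D$ vanishes on $GL(Y)$, and
$D(T)\equiv\dim Y=\delta(g)$.

By Theorem \ref{goalGL} it suffices to check that $i(g,v)=\dim Y-h$. Write $Z(g,v)=Z_1\oplus Z_2$
with $Z_1\subset Y$ and $Z_2\subset Y'$. The pairing between them has rank $h$. A stable subspace of
$v^\perp$ is therefore orthogonal to a non-degenerate subspace of dimension $2h$, which gives
$i(g,v)\le\dim Y-h$. Equality is attained by $(Y\cap Z_2^\perp)\oplus(Z_2\cap Z_1^\perp)$.

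\emph{Case 3: $P=f^m$, with $f$ irreducible.} Lemmas \ref{reverse}(ii) and \ref{orbit} apply, unless
we are in the orthogonal case and $f=x\pm1$.
\end{proof}

From now on $V$ is quadratic. Let $\U\subset G$ be the set of unipotent elements, and write $N=g-1$.
Let $\Sigma$ be the union of the supports of all skew distributions on $X_r\cap(\U\times V)$. The map
$g\mapsto-g$ preserves $X_r$, $\delta$ and skewness. So it remains to prove that $\Sigma$ is empty.

\section{Automorphisms and a restriction on the support}\label{auto}
\begin{lemma}\label{tau}
The involution $\tau(g,v)=(gr_v,v)$ of $X_r\cap\{Q(v)\ne0\}$ preserves skew distributions.
\end{lemma}
\begin{proof}
It preserves $i(g,v)$, since $r_v$ is trivial on $v^\perp$, and it commutes with $G$. We have
$\iota\tau=j\tau\iota$, where $j(g,v)=(r_vgr_v,v)$. Localize along $Q(v)$ and apply Frobenius descent
along $v$. On the fiber, $j$ is the action of $-r_v$, which fixes $v$. So $j$ multiplies equivariant
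distributions by $u^{D(-r_v)}=u^{n-1}$. Finally, $\delta(gr_v)\equiv\delta(g)+n-1\pmod2$.
\end{proof}

\begin{lemma}\label{rho}
Let $f\in F[x,x^{-1}]$ with $f(1)\ne0$, and put $f^*(x)=f(x^{-1})$. If $\chr F\ne2$, assume $f=f^*$.
Then $\rho_f(g,v)=(g,f(g)v)$ preserves skew distributions on $X_r\cap(\U\times V)$.
\end{lemma}
\begin{proof}
This map preserves $Z(g,v)$ and commutes with $G$, and $\iota\rho_f=\rho_{f^*}\iota$. So it suffices
to show, in characteristic $2$, that $\vartheta=\rho_f\rho_{f^*}^{-1}$ fixes all equivariant
distributions.

Expanding both sides gives $Q(f(g)x)=Q(f^*(g)x)$. Hence $c(g)=f(g)f^*(g)^{-1}$ is an isometry. We
have $D(c(g))=0$, since $f$ can be joined to $1$ in a connected family. Also $c(g)$ is unipotent, so
$c(g)$ and $\vartheta$ have $2$-power order. The group $G\times\langle\vartheta\rangle$ has the same
orbits as $G$, and $c(g)^{-1}\vartheta$ fixes $(g,v)$. By Lemma \ref{orbit}, $\vartheta$ has no
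eigenvalue other than $1$ on equivariant distributions.
\end{proof}

\begin{proposition}\label{isotropic}
If $(g,v)\in\Sigma$, then $Z(g,v)$ is isotropic.
\end{proposition}
\begin{proof}
Write $Z=Z(g,v)$, and suppose first that $Q(v)\ne0$. Cut off by a function of $Q(v)$, apply $\tau$,
and extend by zero. Proposition \ref{desc} shows that $gr_v$ or $-gr_v$ is unipotent.

Let $\chr F=2$. Then $gr_v$ has the same characteristic polynomial as $g$. The ratio of the two
polynomials is $1+\ip{(x-g)^{-1}gv}v/Q(v)$. So $\ip{g^jv}v=0$ for all $j$, and $Z$ is isotropic. Now
let $(g,v)\in\Sigma$ be arbitrary. Either $Z$ is totally singular, or it has a generator $f(g)v$ on
which $Q\neq0$. In the second case apply $\rho_f$.

Let $\chr F\ne2$ and $Q(v)\ne0$. Since $\det(gr_v)=-1$, it is $-gr_v$ that is unipotent. But $g$ and
$gr_v$ agree on the stable subspace $Z^\perp$, so $Z=V$. At any point of $\U\times V$ with $Z=V$, the
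isometric involution $T:f(g)v\mapsto f^*(g)v$ is defined, and $(T,-1)$ fixes the point. It acts on
$N^jV/N^{j+1}V$ by $(-1)^j$, so $D(T)\equiv\lfloor n/2\rfloor=\delta(g)$. By Lemma \ref{orbit},
$\Sigma$ avoids this open subset.

Hence $Q(v)=0$ on $\Sigma$. Lemma \ref{rho} gives $Q(f(g)v)=0$ for all $f=f^*$ with $f(1)\ne0$, and by
Zariski density for all $f=f^*$. Polarizing gives $2\ip{g^jv}v=\ip{(g^j+g^{-j})v}v=0$.
\end{proof}

\section{Stratification in characteristic $2$}\label{strat}
In characteristic $2$ an isotropic subspace need not be totally singular, and a unipotent element need
not be split. This section removes both difficulties.

\begin{proposition}\label{nonsplit}
Let $\chr F=2$. Let $\U'\subset\U$ be a fiber of $(D,\theta)$ whose elements are not split and have
$i(g)\le r$. Then every skew distribution on $\U'\times V$ is zero.
\end{proposition}
\begin{proof}
Suppose that the space $\mathcal B$ of these distributions is non-zero. The set $\U'\times V$ is closed
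in $X_r$. So $\mathcal B$ is supported on the subset $R$ where $Z=Z(g,v)$ is isotropic. On $R$ the
vector $Nv$ is orthogonal to $v$, and it is singular by \eqref{QN}. Define
$$\eta_t(g,v)=(E_{Nv,tv}\,g,\ v)\qquad(t\in F).$$
The Eichler factor is trivial on $Z$ and on $V/Z$, so $\eta_t$ is a homeomorphism of $R$. It commutes
with $G$. It commutes with $\iota$ because $g^{-1}E_{Nv,tv}^{-1}g=E_{(g^{-1}-1)v,tv}$. Hence it
preserves $\mathcal B$.

Choose a $GL(V)$-class $\mathcal O$ of largest dimension among those that occur in supports of elements
of $\mathcal B$. Let $(g,v)$ lie in such a support, with $g\in\mathcal O$. Apply Lemma \ref{tangent} to
the curve $E_{Nv,tv}g$. Since $N+N^*=g+g^{-1}=N^*N$, where $*$ is the adjoint, we get
\begin{equation}\label{Lambda}
\ip{BNv}{Nv}=\ip{Bv}{Nv}+\ip{BNv}v=0\quad\text{for all $B$ commuting with $g$.}
\end{equation}
Let $\Lambda_g$ be the set of $v$ with $(g,v)\in R$ that satisfy \eqref{Lambda}. These conditions are
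closed over $\mathcal O$, where the centralizers form a vector bundle.

The space $\mathcal B$ is stable under Fourier transform in $v$ and under multiplication by
$\psi(tQ(v))$. Consider all distributions on $(\mathcal O\cap\U')\times V$ whose transforms under the
group generated by these operators are supported on $\{v\in\Lambda_g\}$. They form a non-zero closed
module over $\Sc(\mathcal O\cap\U')$. Localization gives $g\in\U'$ and $\eta\ne0$ on $V$ with all
transforms supported on $\Lambda_g$.

Let $S$ be the span of $\Lambda_g$; it is $g$-stable. Every transform of $\eta$ is supported on $S$ and
invariant under translation by $S^\perp$. So $S^\perp\subset S$. Applying the invariance to both $\eta$
and $\psi(tQ)\eta$ shows that $Q$ vanishes on $S^\perp$.

Write $V$ as an orthogonal sum of modules $V_a$ that are free over $F[N]/N^{d_a}$ (Lemma
\ref{reverse}(i)). Let $v\in\Lambda_g$, and suppose the component $w_a$ of $Nv$ lies in
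$N^jV_a\setminus N^{j+1}V_a$. The endomorphisms of $V_a$ commuting with $g$ send $w_a$ to every element
of $N^jV_a$. By \eqref{Lambda}, $w_a\in(N^jV_a)^\perp\cap V_a=N^{d_a-j}V_a$, so $2j\ge d_a$. Thus $NS$
lies in the isotropic subspace $\bigoplus N^{\lceil d_a/2\rceil}V_a$. It is spanned by singular vectors,
so it is totally singular.

Now $I=S^\perp+NS$ is stable and totally singular, and $NI^\perp\subset NS\subset I$. Hence $g$ is
split, a contradiction.
\end{proof}

\begin{proposition}\label{singular}
In any characteristic, $Z(g,v)$ is totally singular on $\Sigma$. If $\Sigma\ne\emptyset$, the Witt index
of $V$ is at most $r$.
\end{proposition}
\begin{proof}
If $g\in\U$ and $Z(g,v)$ is totally singular, then $i(g,v)=i(g)$ by Lemma \ref{kernel}(i). So for
$\chr F\ne2$ both claims follow from Proposition \ref{isotropic} and Lemma \ref{kernel}(ii).

Let $\chr F=2$. Suppose $\xi\neq0$ is skew on a fiber of $(D(g),\theta(g),Q(v))$ with $Q(v)\ne0$. Take
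$(g,v)$ in its support; then $gr_v$ is also unipotent. Let $I$ be maximal among the $g$-stable totally
singular subspaces of $v^\perp$, so that $\dim I\le r$. Use bars for objects induced on $I^\perp/I$. The
isometries $\bar g$ and $\bar g\bar r_v$ agree on $\bar v^\perp$, and fix no non-zero singular vector
there.

One of them has all its fixed vectors in $\bar v^\perp$. Indeed, suppose $\bar gx_0=x_0$ with
$\ip{x_0}{\bar v}\ne0$, and $\bar g\bar r_vx=x$. Then $\ip x{x_0}=\ip{\bar r_vx}{x_0}$, which forces
$\ip x{\bar v}=0$. For the corresponding element $g_1\in\{g,gr_v\}$, the subspace $I$ is maximal among
all stable totally singular subspaces, and $\bar g_1\ne1$. So $g_1$ is not split, and $i(g_1)\le r$. By
Lemma \ref{kernel}(ii), either $\xi$ or $\tau\xi$ contradicts Proposition \ref{nonsplit}.

Hence $Q(v)=0$ on $\Sigma$, and $Z(g,v)$ is totally singular by Lemma \ref{rho}. If
$\Sigma\ne\emptyset$, localize along $(D,\theta)$. We get a fiber that carries a non-zero skew
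distribution and on which $i(g)\le r$. Its elements are split by Proposition \ref{nonsplit}, so $i(g)$
is the Witt index.
\end{proof}

\section{Handling the null cone: end of the proof of Theorem \ref{goal}}\label{null}
Suppose $\Sigma\ne\emptyset$. Then $X_r=G\times V$, and all skew distributions are supported on the
closed set
$$\Y=\{(g,v)\in G\times V:Z(g,v)\text{ is totally singular}\}.$$
Fourier transform in $v$ preserves skewness. Put $s_a(g,v)=(g,av)$. By Lemma \ref{homog}, every skew
$\xi$ satisfies
\begin{equation}\label{first}
\xi(\varphi\circ s_a)=\kappa(a)|a|^{-n/2}\xi(\varphi).
\end{equation}
We will compute this homogeneity in a second way.

\subsection{The largest cyclic subspace}
Let $k$ be the maximum of $\dim Z(g,v)$ on $\Sigma$. Choose a skew $\xi$ on $\U\times V$ whose support
attains it. Then $\hat\xi$ is supported on $\{N^kv=0\}$. So for each $x\in V$, the distribution $\xi$ is
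invariant under $(g,v)\mapsto(g,v+(N^*)^kx)$. Its support lies in $\{Q(v)=0\}$, and $\im(N^*)^k=\im N^k$.
Therefore
\begin{equation}\label{Nk}
Q(N^kx)=0\quad\text{for all $x\in V$ and all $(g,v)\in\operatorname{supp}\xi$.}
\end{equation}
In particular $k\ge1$. Also $k\le r$, by Proposition \ref{singular}.

\subsection{Fourier transform along a unipotent radical}
Fix a singular vector $v\ne0$, with stabilizer $G_v$. Let $\Y^\circ$ be the part of $\Y$ where the vector
is non-zero, and $\Y_v\subset G$ the fiber over $v$. By Witt's theorem and Frobenius descent, we identify
skew distributions on $\Y^\circ$ with distributions on $\Y_v$. The regular space $E=v^\perp/Fv$ acts on
$\Y_v$ by $g\mapsto E_{v,x}g$. This action preserves $Z(g,v)$, because $E_{v,x}$ is the identity modulo
$Fv$ on $v^\perp$.

\begin{lemma}\label{spectrum}
Every skew distribution on $\Y^\circ$ has its spectrum in the cone of $E$.
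\end{lemma}
\begin{proof}
Choose a square $a\in F^\times$ with $|a-1|<1$ and $a^2\ne1$. Let $\zeta$ be skew on $\Y^\circ$. For
$\varphi\in\Sc(\Y)$, the function $\varphi-\varphi\circ s_a$ lies in $\Sc(\Y^\circ)$. So $(1-s_a)\zeta$
extends to a skew distribution on $\Y$, and \eqref{first} gives $(1-s_a)^2\zeta=0$. Each test function is
fixed by a $p$-power of $s_a$, and $\ell\ne p$. Hence $s_a\zeta=\zeta$.

Let $C_t$ be the action of the spectral function $\psi(tQ)$. It commutes with conjugation by $G_v$. On
equivariant distributions, left and right translation by $E_{v,x}$ agree. Inversion exchanges left
translation by $E_{v,x}$ with right translation by $E_{v,-x}$, and $Q$ is even. So $C_t$ preserves skew
distributions.

Since $E_{av,x}=E_{v,ax}$, conjugation by $s_a$ changes $C_t$ into $C_{a^{\pm2}t}$. As $s_a$ acts
trivially, so does $C_{(a^2-1)t}$ for every $t$.
\end{proof}

\subsection{Descent to the largest stratum}
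Suppose $Z=Z(g,v)$ has dimension $k$. It has a unique basis $w_1,\dots,w_k$ with $w_k=v$ and
$$gw_i=w_{i-1}+c_i(g)v\qquad(w_0=0).$$
Namely, if $x^k+a_1x^{k-1}+\dots+a_k$ is the characteristic polynomial of $g|_Z$, then
$w_{k-i}=(g^i+a_1g^{i-1}+\dots+a_i)v$. The action of $E$ does not change this basis, and
\begin{equation}\label{ci}
c_i(E_{v,x}g)=c_i(g)-\ip{w_{i-1}}x.
\end{equation}
Restrict $\xi$ to the open set $\dim Z\ge k$, and apply Frobenius descent along this basis. By Witt's
theorem such bases form one orbit. We obtain a distribution $\zeta\ne0$ on the fiber, whose spectrum lies
in the cone of $E$.

On the support of $\zeta$ the operator $g|_Z$ is unipotent. So the $c_i$ are constant there, and $g|_Z$
is a fixed operator $A$. Thus multiplication by $\psi(tc_i(g))$ changes $\zeta$ only by a scalar. By
\eqref{ci} it translates the spectrum by $\pm tw_{i-1}$. So the spectrum is stable under $Z/Fv$. Since it
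lies in the cone, it consists of singular vectors of $Z^\perp/Fv$.

Write $V=Z\oplus V'\oplus Z^*$, with $Z^*$ totally singular and dual to $Z$, and $V'=(Z+Z^*)^\perp$. Put
$n'=n-2k$. We have shown:
\begin{enumerate}
\item[(1)] $\zeta$ is invariant under left translation by $E_{v,z}$ for $z\in Z$. For the action of $V'$
by $g\mapsto E_{v,y}g$, its spectrum lies in the cone of $V'$.
\end{enumerate}
Let $U$ be the group of isometries that are trivial on $Z$ and on $Z^\perp/Z$. It lies in the stabilizer
of the basis, and $D$ is trivial on it. So:
\begin{enumerate}
\item[(2)] $\zeta$ is invariant under conjugation by $U$, and \eqref{Nk} holds on its support.
\end{enumerate}
Let $m_a$ act by $a,1,a^{-1}$ on $Z,V',Z^*$; then $D(m_a)=0$. We have
$s_a(g,v)=m_a\cdot(m_a^{-1}gm_a,v)$. The space of bases of totally singular $k$-spaces is cut out
transversally in $V^k$ by $k(k+1)/2$ quadratic equations. So scaling by $a$ multiplies its invariant
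measure by $|a|^\Delta$, where
$$\Delta=kn-k(k+1)=kn'+k(k-1).$$
Substituting \eqref{first} in the formula for Frobenius descent gives:
\begin{enumerate}
\item[(3)] $\zeta(\varphi\circ\Ad m_a^{-1})=\kappa(a)|a|^{\Delta-n/2}\zeta(\varphi)$.
\end{enumerate}
Localize along the isometry $g'$ that $g$ induces on $Z^\perp/Z=V'$. We get $\zeta\neq0$ that satisfies
(1)--(3) and is supported on one coset $Ug_1$. Here $g_1$ acts on $Z,V',Z^*$ by $A$, $g'$ and the inverse
transpose $A_*$ of $A$.

\subsection{The second homogeneity}
The group $U$ is a central extension of $Z\otimes V'$ by $\wedge^2Z$. Under $z\otimes y\mapsto E_{z,y}$
and $z\wedge z'\mapsto E_{z,z'}$, the map $\Ad m_a$ scales these spaces by $a$ and $a^2$.

Conjugation by $\beta\in\wedge^2Z$ acts on $Ug_1$ as left translation by $(1-\wedge^2A)\beta$. These
vectors and $v\wedge Z$ span $\wedge^2Z$, because $A^iv\wedge A^jv\equiv v\wedge A^{j-i}v$ modulo the
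image of $1-\wedge^2A$. So $\zeta$ is invariant under $\wedge^2Z$, and descends to $Z\otimes V'$. There,
conjugation by $\beta$ is translation by $(1-A\otimes g')\beta$. For
$\beta\in\operatorname{span}(v,\dots,A^{k-2}v)\otimes V'$, these vectors form a complement to
$v\otimes V'$.

Thus $\zeta$ is the product of Haar measure on $\wedge^2Z$, Haar measure on this complement, and a
distribution $\eta$ on $V'$. A point $y\in V'$ corresponds to $E_{v,y}g_1$. By (1), $\hat\eta$ is
supported on the cone.

We claim that $\eta$ is supported on the cone too. Let $g=E_{v,y}g_1$ and $x\in Z^*$, and put
$\lambda(x)=\ip{A_*x}v$. Modulo $Z$ we have $gx\equiv A_*x+\lambda(x)y$. Since $(A_*-1)^k=0$,
$$N^kx\equiv\sum_{i=0}^{k-1}\lambda\big((A_*-1)^ix\big)\,(g'-1)^{k-1-i}y\pmod Z.$$
The $k$ linear forms $\lambda\circ(A_*-1)^i$ are independent, because $A^{-1}v$ is a cyclic vector. So
$N^kx\equiv y$ for some $x$. If $y$ is in the support of $\eta$, then \eqref{Nk} gives $Q(y)=0$.

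Lemma \ref{homog} therefore applies to $\eta$. The function $\kappa$ is the same, since $V'$ is Witt
equivalent to $V$. The two Haar measures contribute $|a|^{\Delta-n'}$, so
$$\zeta(\varphi\circ\Ad m_a^{-1})=\kappa(a^{-1})|a|^{\Delta-n'/2}\zeta(\varphi).$$
Compare this with (3), using $\kappa(a^{-1})=\kappa(a)$. We get $|a|^k=1$ in $C$ for all $a\in F^\times$.
Since $1\le k\le r$, this contradicts $(B_r)$. Theorem \ref{goal} is proved, and with it Theorems
\ref{complex} and \ref{jacobi} and the implications (c)$\Rightarrow$(b)$\Rightarrow$(a).

\section{Failure of multiplicity one}\label{failure}
We prove that (a) implies (c). Suppose $q^k=1$ in $C$ for some $1\le k\le r$. We may take
$C=\overline{\mathbb F}_\ell$, since irreducible representations over this field are absolutely
irreducible.

We use \emph{generic irreducibility}. For a connected reductive group, let $\varsigma$ be an irreducible
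representation of a Levi subgroup. Then the representation parabolically induced from
$\varsigma\otimes\omega$ is irreducible for $\omega$ in a non-empty Zariski open set of unramified
characters. This is \cite[Theorem 5.1]{D1} for groups with a cocompact lattice. In general it is deduced
from second adjointness in \cite{D2}, and second adjointness is \cite[Corollary 1.3]{DHKM}.

Let $\tau$ be an irreducible cuspidal representation of $GL_k(K)$ of level zero. It is compactly induced
from $K^\times GL_k(\mathcal O_K)$ \cite[III.3]{Vig}. The character $|\det|_K$ is trivial on this
subgroup, because $q^k=1$. Hence
\begin{equation}\label{self}
\tau\otimes|\det|_K\cong\tau.
\end{equation}
For $z\in C^\times$ put $\tau_z=\tau\otimes z^{\operatorname{val}\det}$.

Choose totally singular $k$-spaces $Y,Y^*\subset V$ in duality, and let $V_0\subset W_0$ be the orthogonal
complements of $Y+Y^*$. Let $P=MN$ and $\bar P=M\bar N$ be the stabilizers of $Y$ and $Y^*$ in $G$. In
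type $GL$, let $Y\subset V$ be spanned by the first $k$ basis vectors, and take the opposite block
triangular subgroups. Then $M=GL(Y)\times G_0$ and $M\cap H=GL(Y)\times H_0$. The modulus characters of
these parabolic subgroups of $G$ and $H$ are powers of $|\det|_K$ on $GL(Y)$. They are trivial on $G_0$
and $H_0$; in type $GL$ this uses $q^k=1$.

We need irreducible representations $\pi_0$ of $G_0$ and $\rho_0$ of $H_0$ with a non-zero map
$\lambda\in\Hom_{H_0}(\pi_0,\rho_0)$. Take both trivial, unless the pair is orthogonal and $W_0$ or $V_0$
is a hyperbolic plane. In that case let $\omega$ be a generic unramified character of the special
orthogonal group $F^\times$ of the plane. If the plane is $W_0$, take $\pi_0=\omega$ and $\rho_0=1$. If it
is $V_0$, take $\rho_0=\omega$, and let $\pi_0$ be the principal series of $SO(W_0)=PGL_2(F)$ induced from
$\omega$. In type $O$, induce $\omega$ to the orthogonal group of the plane, and extend the other
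representation trivially. Frobenius reciprocity gives $\lambda$.

With unnormalized induction put
$$\pi=\Ind_P^G(\tau_z\boxtimes\pi_0),\qquad\rho=\Ind_{P\cap H}^H(\tau_z\boxtimes\rho_0),$$
and define $\bar\pi,\bar\rho$ in the same way with $\bar P$. Let $m$ be the central element of $M$ given by
a uniformizer on $Y$. By the geometric lemma \cite[II.2]{Vig}, $m$ has finitely many eigenvalues on the
Jacquet module $\pi_{\bar N}$. They have the form $cz^j$, with $c$ independent of $z$ and $j\le k$. The
exponent $j=k$ occurs only for the open cell $P\bar N$.

So for all but finitely many $z$, the piece coming from the open cell is a direct summand. By \eqref{self}
it is isomorphic to $\tau_z\boxtimes\pi_0$. We get a map $\mathcal J:\pi\to\bar\pi$ such that, for $f$
supported in $P\bar N$, the value $(\mathcal Jf)(1)$ is $\int_{\bar N}f$ up to an automorphism of the space
of $\tau$. In the same way we get a non-zero map $\rho\to\bar\rho$. The same argument with $N$ shows that
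these four representations have only scalar endomorphisms.

For generic $z$ all four are irreducible. For connected groups this is generic irreducibility. In type
$O$, each of them either restricts irreducibly to the identity component, or is induced from an irreducible
representation of it. In the second case it is irreducible because its endomorphisms are scalar. In
particular $\bar\rho\cong\rho$.

Restricting functions to $H$ and applying $\lambda$ gives non-zero $H$-maps $\alpha:\pi\to\rho$ and
$\bar\alpha:\bar\pi\to\bar\rho$. The set $PH$ is closed. It does not contain $\bar N$, because some element
of $\bar N$ moves $Y$ out of $V$. Choose $f\in\pi$ supported in $P\bar N\setminus PH$ with
$(1\otimes\lambda)\int_{\bar N}f\ne0$. Then $\alpha(f)=0$ and $\bar\alpha(\mathcal Jf)\ne0$. So $\alpha$ and
$\bar\alpha\mathcal J$ are independent, and $\dim\Hom_H(\pi,\rho)\ge2$. This completes the proof of Theorem
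\ref{main}.

\section{Proofs of the corollaries}\label{cors}
\begin{proof}[Proof of Corollary \ref{bessel}]
Let $W=V\oplus Kf$, where $f$ is singular, orthogonal to $Y+Y^*$, and $\ip xf=\phi(x)$ for $x\in V_1$. Then
$V\subset W$ defines a pair of the same type, with smaller group $G_V$. The subspace $Y^+=Y+Kf$ is totally
singular, and $(Y^+)^\perp/Y^+=V_0$.

Choose a cuspidal representation $\tau$ of $GL(Y^+)$ that is not an unramified twist of its conjugate dual.
Require also that no unramified twist of either occurs in the cuspidal supports of $\pi^\vee$ and
$\pi_0^\vee$. Twisting any cuspidal representation by a suitable ramified character achieves this. Let $\Pi$
be induced from $\tau\boxtimes\pi_0^\vee$ on the stabilizer of $Y^+$. The stabilizer of its inertial class in
the Weyl group lies in the Levi subgroup, so $\Pi$ is irreducible by \cite{Roche}.

Restrict $\Pi$ to $G_V$. The totally singular $(k+1)$-spaces contained in $V$ form a closed set. The quotient
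of $\Pi$ attached to it is parabolically induced from $\tau$, so it has no part in the Bernstein component of
$\pi^\vee$. By Witt's theorem the other subspaces form finitely many open orbits.

The stabilizer of $Y^+$ in $G_V$ maps onto the product of $H_0$ with the mirabolic subgroup of $GL(Y^+)$. The
preimage of the upper unitriangular group is $N$, and $\nu$ comes from a generic character of that group. On
the mirabolic subgroup, $\tau$ is compactly induced from any generic character \cite[Section 5]{BZ}. So this
orbit contributes $\operatorname{ind}_{H_0N}^{G_V}(\pi_0^\vee\otimes\nu^{-1})$. Hence
$\Hom_{H_0N}(\pi,\pi_0\otimes\nu)$ embeds in $\Hom_{G_V}(\Pi,\pi^\vee)$, and Theorem \ref{complex} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exotic}]
Write $W=V\perp Fe$ and $c=Q(e)$. The image of $SO(W)$ consists of those $g\in Sp(V)$ for which
$Q\circ g-Q=c\lambda^2$ with $\lambda$ a linear form. Since $[F:F^2]=2$, we may choose $\psi$ so that the
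annihilator of $F^2$ is $cF^2$.

The Heisenberg group $\mathcal H=V\times F$ is commutative in characteristic $2$. Let $\mathcal A$ be the
closed set of its characters that restrict to $\psi$ on $F$. Each quadratic form $Q'$ with polar form
$\ip\cdot\cdot$ gives such a character, namely $\psi(t+Q'(v))$. Every character of $F$ has the form
$x\mapsto\psi(ax^2)$, so this map onto $\mathcal A$ is surjective and open. Two forms give the same character
exactly when they differ by some $c\lambda^2$.

Thus $SO(W)$ is the stabilizer of the character given by $Q$. Isometry classes of regular forms are open. So
all $Sp(V)$-orbits in $\mathcal A$ are open, and hence closed. Frobenius descent, extension by zero and Fourier
transform on $\mathcal H$ now embed the $SO(W)$-invariant distributions on $Sp(V)$ in the invariant
distributions on $Sp(V)\times V\times F$. The embedding commutes with $g\mapsto g^{-1}$. In characteristic $2$
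we have $(1,-1)\in\tG(V)$, so Theorem \ref{goal} shows that inversion acts trivially. Apply Lemma
\ref{GKlemma}.
\end{proof}

\appendix
\section{Linear algebra in the classical groups}\label{app}
\begin{proof}[Proof of Lemma \ref{reverse}]
The ring $R=K[g]\cong K[x]/f^d$ is local, and the adjoint is an involution $*$ of it. Choose a linear form
$\lambda$ on $R$ that is non-zero on $f^{d-1}R$. Define a sesquilinear form $b:V\times V\to R$ by
$\lambda(a\,b(x,y))=\ip{ax}y$ for all $a\in R$. Then $b(y,x)=\varepsilon\,b(x,y)^*$ for a fixed unit
$\varepsilon$. Some value of $b$ is a unit, since $f(g)^{d-1}\neq0$, and so $\varepsilon\varepsilon^*=1$.

If some $b(x,x)$ is a unit, then $Rx$ is free and splits off orthogonally. Otherwise choose $x,y$ with
$b(x,y)$ a unit. Their Gram matrix is invertible, so $Rx\oplus Ry$ splits off. This proves (i) by induction.

To construct $T$, it suffices to treat one such summand. Write $v=f(g)^je$, where $e$ is part of a basis over
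$R$. In rank one put $T(ae)=a^*e$. In rank two take a basis $e,e'$. Then $b(e,e')$ is a unit, because $b(e,e)$
is not. Put
$$T(ae+a'e')=a^*e+a'^*ce',\qquad c^*=b(e',e)/b(e,e').$$
We have $cc^*=1$. Checking on basis vectors gives $T^2=1$ and $b(Tx,Ty)=b(y,x)$, and clearly $TgT=g^{-1}$. Next,
$f(g)^*=wf(g)$, where $w=\overline{f(0)}g^{-\deg f}$ satisfies $ww^*=1$. Replacing $T$ by $w^{-j}T$ keeps these
properties and gives $Tv=v$.

In the orthogonal case $g-1$ and $g-g^{-1}$ are invertible. Then $T$ preserves $Q$ by \eqref{QN}, and
$\delta(g)=n/2$. Each $x$ can be written uniquely as $y+gy'$ with $y,y'$ fixed by $T$, namely with
$y'=(g-g^{-1})^{-1}(x-Tx)$. So $T-1$ has rank $n/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{kernel}]
(i) Let $I'$ be another maximal stable totally singular subspace. Then $I+(I'\cap I^\perp)$ is stable and
totally singular, so $I'\cap I^\perp=I\cap I'$. Likewise $I\cap I'^\perp=I\cap I'$. Taking orthogonal complements
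gives $I^\perp=I+(I^\perp\cap I'^\perp)$. So $I^\perp/I\cong(I^\perp\cap I'^\perp)/(I\cap I')$, which is symmetric
in $I$ and $I'$.

Let $\bar V=I^\perp/I$, with induced operators $\bar g$ and $\bar N=\bar g-1$. By maximality,
$\ker\bar N=(\im\bar N)^\perp$ is anisotropic. If $g$ is split, $\bar V$ is therefore anisotropic.

(ii) If $\chr F\ne2$, every vector in $\ker\bar N\cap\im\bar N$ is singular, so $\bar N=0$.

Let $\chr F=2$. If $\bar N^2\ne0$, there is $x\in\im\bar N$ with $0\ne\bar Nx\in\ker\bar N$. Then $Q(\bar Nx)=0$ by
\eqref{QN}, which is impossible. So $\im\bar N\subset\ker\bar N$, and $Q$ is additive and injective on $\im\bar N$.
Hence $s=\dim\im\bar N\le[F:F^2]=2$. If $w=\bar Nx\ne0$, then $r_w\bar g$ fixes $x$ and $\ker\bar N$. It follows
that $\bar g$ is the product of the reflections in a basis $w_1,\dots,w_s$ of $\im\bar N$.

Now $g$ is a product of a lift of $\bar g$ and Eichler transformations. So $D(g)\equiv s$ and
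$\theta(g)=\prod Q(w_i)$. There are three cases.
\begin{itemize}
\item If $s=0$, then $g$ is split and $(D,\theta)=(0,1)$.
\item If $s=1$, then $D=1$. The space $w_1^\perp\subset\bar V$ is the anisotropic part of
$V\perp\langle\theta(g)\rangle$. So $\theta(g)$ determines $\dim\bar V$.
\item If $s=2$, then $D=0$, and $\theta\ne1$ by anisotropy. The form $Q$ takes every value on $\im\bar N$, which
forces $\ker\bar N=\im\bar N$. So $\dim\bar V=4$.\qedhere
\end{itemize}
\end{proof}

\end{document}
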